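# Soliton resolution at all times for the energy-critical wave equation, without symmetry and in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study solutions of the focusing energy-critical wave equation on $\mathbb R^N$, $N\ge3$, that stay bounded in the energy space. We prove that every sequence of times tending to the maximal time has a subsequence along which the solution is a sum of decoupled travelling waves, a fixed radiation term, and an error that vanishes in the energy space. No symmetry, size or nondegeneracy assumption is made, and finite-time blow-up is included. We also prove the Duyckaerts–Kenig–Merle rigidity conjecture for solutions with the compactness property in every dimension.

## 1. Introduction

Let $N\ge3$, $\alpha=\frac{N-2}2$, $p=\frac{N+2}{N-2}$ and $\mathcal H=\dot H^1\times L^2$. We consider real solutions of
$$\Box u:=u_{tt}-\Delta u=f(u):=|u|^{p-1}u,\qquad \vec u=(u,u_t)\in C_t\mathcal H. \tag{1.1}$$
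Let $Q\in\dot H^1\setminus\{0\}$ solve $-\Delta Q=f(Q)$, and write $E(Q)$ for its energy. For $|\ell|<1$, the Lorentz transform $Q_\ell$ is a *travelling wave* of velocity $\ell$. Let $\vec Q[\ell,\lambda,a]$ denote the Cauchy data at $t=0$ of $\lambda^{-\alpha}Q_\ell(t/\lambda,(x-a)/\lambda)$. The soliton resolution conjecture predicts that a bounded solution splits into such waves and radiation.

### Previous results

*Radial solutions.* Resolution was proved by channels of energy for odd $N$ [10, 13], $N=4$ [9] and $N=6$ [5]. Jendrej and Lawrie [16] proved it for all $N\ge4$ by a virial argument. Contreras Hip [6] studies the linearized channel estimates in even dimensions $N\ge8$.

*No symmetry, one sequence of times.* For $N=3,4,5$, Duyckaerts, Jia, Kenig and Merle [8] proved resolution along one well-chosen sequence of times, using the radiation term constructed in [12].

*No symmetry, all times.* Chen, Holmer and Shen [4, Theorem 2.4] proved resolution along a subsequence of any prescribed sequence, for global solutions in dimension $3$. They also settled the rigidity conjecture of [11] in that dimension. For $N=5$ they treated a single nondegenerate soliton [3]. Collot, Duyckaerts, Kenig and Merle treated compactly supported data with at most two ground states of distinct velocities (see [4, §1.1]). The examples in [2, 3] show that the profiles can depend on the subsequence.

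### New results

**Theorem 1.** *Let $N\ge3$. Let $u$ solve (1.1) on its maximal forward interval $[0,T_+)$, with $\sup_t\|\vec u(t)\|_{\mathcal H}<\infty$. There exist $M_\infty\ge0$ and a radiation term $\vec u_{\rm rad}$, which is a finite-energy free wave if $T_+=\infty$ and a fixed element of $\mathcal H$ if $T_+<\infty$, with the following property. Every sequence $t_n\uparrow T_+$ has a subsequence along which*
$$\vec u(t_n)=\vec u_{\rm rad}(t_n)+\sum_{j=1}^J\vec Q^j[\ell_j,\lambda_n^j,a_n^j]+o_{\mathcal H}(1),\qquad \sum_{j=1}^J E(Q^j)=M_\infty,$$
$$\frac{\lambda_n^j}{\lambda_n^k}+\frac{\lambda_n^k}{\lambda_n^j}+\frac{|a_n^j-a_n^k|}{\lambda_n^j}\to\infty\qquad(j\ne k).$$
*If $T_+=\infty$, then $\lambda_n^j+|a_n^j-\ell_jt_n|=o(t_n)$. If $T_+<\infty$, then $\lambda_n^j+|a_n^j-x_j-\ell_j(t_n-T_+)|=o(T_+-t_n)$, where $x_j$ belongs to a fixed finite set.*

In particular, the distance from $\vec u(t)-\vec u_{\rm rad}(t)$ to the set of decoupled sums of travelling waves tends to zero as $t\to T_+$.

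**Theorem 2.** *Let $N\ge3$ and $|\ell|<1$. Let $u$ be a solution on $\mathbb R$, bounded in $\mathcal H$. Suppose that for every $\epsilon>0$,*
$$\lim_{t\to\pm\infty}\int_{|x-\ell t|>\epsilon|t|}\big(|\nabla_{t,x}u|^2+|u|^{p+1}\big)\,dx=0.$$
*Then $u$ is zero or a travelling wave.*

**Corollary 3.** *Let $N\ge3$. A nonzero maximal solution whose trajectory is precompact in $\mathcal H$ modulo translations and dilations is a travelling wave.*

To my knowledge, Theorem 1 is new for global solutions when $N\ge4$ and for finite-time blow-up in every dimension. For $N\ge6$ it is new even along one sequence. Corollary 3 is new for $N\ge4$; the result of [11] requires a nondegeneracy assumption.

In the global three-dimensional case, [4] also shows that the velocities, and the mass at each velocity, do not depend on the subsequence. Here such independence is proved only for the radiation and the total mass $M_\infty$.

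### The method

The energy on the hyperboloids around a spacetime point is formally decreasing. This fact underlies the Morawetz estimates in [8, 18, 19].

Suppose that a group of solitons has size $1$ at time $0$ and size $o(R)$ at times $\pm R$. Place vertices at times $\mp T$, with $1\ll T\ll R$. If tails are ignored, the two hyperboloidal energies at time $0$ add up to twice the energy, up to $O(T^{-2})$. At times $\pm R$ each is almost equal to the energy. The dissipation is therefore $O(T^{-2})$. It also controls $T^{-1}\iint u_t^2$, so the group is at rest. An argument using both sides of a prescribed time also appears in [4].

Two things must be supplied. First, the hyperboloidal energy can be infinite for data in $\mathcal H$. Section 3 gives a localized formula whose error is quadratic in the incoming radiation, uniformly in the number of scales. Second, the tails must decay. Section 4 derives this from the same formula, in which the exterior energy has a favourable sign. This replaces the channel inequalities, which fail in even dimensions [7].

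## 2. Preliminaries

Put $2^*=\frac{2N}{N-2}$, $q=\frac{2(N+1)}{N-1}$, $m=\frac{2(N+1)}{N-2}$, $F(u)=|u|^{2^*}/2^*$ and $\partial=\nabla_{t,x}$. Set
$$e=\tfrac12|\partial u|^2-F(u),\qquad e_+=|\partial u|^2+|u|^{2^*},\qquad \|u(t)\|_{\mathcal H(O)}=\|\partial u(t)\|_{L^2(O)}+\|u(t)\|_{L^{2^*}(O)}.$$
Solutions belong to $L^m_{t,x}$ on compact time intervals. Constants may depend on $N$ and on the bound in $\mathcal H$. By Hölder's inequality,
$$\|f(u)-f(u')\|_{L^{q'}}\lesssim(\|u\|_{L^m}+\|u'\|_{L^m})^{p-1}\|u-u'\|_{L^q}. \tag{2.1}$$

We use the standard local theory ([18] for $N\le5$, [1] for $N\ge6$). Here $u_L$ is the free wave with the same data as $u$.

- **(F1)** Given $M,\delta>0$, if the data have norm at most $M$ and $\|u_L\|_{L^m(I\times\mathbb R^N)}$ is small enough, then $u$ exists on $I$ and $\|u\|_{L^m}+\sup_I\|\vec u-\vec u_L\|_{\mathcal H}\le\delta$.
- **(F2)** Data of small norm $a$ give a global scattering solution, called a *small solution*. It satisfies $\|u\|_{L^m}\lesssim a$ and $\sup_t\|\vec u-\vec u_L\|_{\mathcal H}\lesssim a^p$, and it depends continuously on the data.
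- **(F3)** Finite speed of propagation holds. Let $O$ be a ball, the exterior of a ball, or an annulus whose radii have ratio at least $2$. If $\int_Oe_+(t_0)\le\delta_0$, then by extending the data, $u$ agrees on the domain of dependence of $O$ with a small solution of norm $\lesssim\|u(t_0)\|_{\mathcal H(O)}$.

Here $\delta_0>0$ is a fixed constant. Travelling waves do not scatter, so they satisfy $\int e_+>\delta_0$.

### Identities

Raise indices with $\mathfrak g=\mathrm{diag}(-1,1,\dots,1)$. Put $\mathcal L=\frac12\partial^\mu u\partial_\mu u-F(u)$ and $\mathbb T^{\mu\nu}=\partial^\mu u\partial^\nu u-\mathfrak g^{\mu\nu}\mathcal L$. In distributions,
$$\partial_\mu\mathbb T^{\mu\nu}=0,\qquad \partial^\mu u\partial_\mu u=|u|^{2^*}-\tfrac12\Box(u^2). \tag{2.2}$$
Write
$$X=(t,x),\qquad \Gamma=\{|x|<t\},\qquad S=t\partial_t+x\cdot\nabla+\alpha,\qquad Z_\ell=\partial_t+\ell\cdot\nabla.$$
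By (2.2), the divergence of $X^\mu\mathcal L-Su\,\partial^\mu u$ is $\mathcal L$. Hence, with $\varrho_\epsilon=((1+\epsilon)t^2-|x|^2)^{1/2}$,
$$\mathcal J_\epsilon^\mu:=\frac{X^\mu\mathcal L-Su\,\partial^\mu u}{\varrho_\epsilon}-\frac{\alpha u^2X^\mu}{2\varrho_\epsilon^3}\qquad\text{satisfies}\qquad\partial_\mu\mathcal J_\epsilon^\mu=-\frac{Su\,(Su+\epsilon tu_t)}{\varrho_\epsilon^3}. \tag{2.3}$$
Put $\varrho=\varrho_0$, and let $B$ be the open unit ball. For $\chi\in C_c^\infty(B)$ define
$$H_\chi(t)=\int\chi(x/t)\,\mathcal J^0_0\,dx=\int\chi(x/t)\Big(\frac{te+u_t(x\cdot\nabla u+\alpha u)}{\varrho}-\frac{\alpha tu^2}{2\varrho^3}\Big)dx.$$

The variables $s=\log\varrho$ and $y=x/t$ identify $\Gamma$ with $\mathbb R\times\mathbb H^N$. In these variables,
$$\varrho^{\alpha+2}\Box z=(\partial_s^2+\partial_s+P)(\varrho^\alpha z),\qquad P=-\Delta_{\mathbb H}-\tfrac{N(N-2)}4\ge\tfrac14 .$$

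**Convention.** The symbol $\iint^{\mathbb H}$ denotes integration against $ds\,d\mathrm{vol}_{\mathbb H}$. Under this symbol, a field $z$ stands for $\varrho^\alpha z$, and $\nabla,\Delta$ are hyperbolic.

Thus $\iint^{\mathbb H}z_s^2=\iint|Sz|^2\varrho^{-3}dx\,dt$, and (2.3) gives
$$H_\chi(R)-H_\chi(T)=-\iint^{\mathbb H}_{T\le t\le R}\big(\chi u_s^2+u_s\nabla\chi\cdot\nabla u\big). \tag{2.4}$$

The operator $P$ is the conformal Laplacian. In the Poincaré coordinate $\xi=x/(t+\varrho)\in B$ we therefore have
$$\Box\big[(t+\varrho)^{-\alpha}\psi(\xi)\big]=-(t+\varrho)^{-\alpha-2}\Delta\psi(\xi). \tag{2.5}$$
If $\psi\in H_0^1(B)$ and $\Delta\psi\in L^{2N/(N+2)}$, then (2.5) holds on $\mathbb R^{1+N}$ after extension by zero. To see this, approximate $\psi$ by functions in $C_c^\infty(B)$. The Jacobian $dy/d\xi$ is smooth and vanishes on $\partial B$, so a spacetime test function pairs $\Delta\psi$ with an element of $H_0^1(B)$. Homogeneity excludes a contribution at the vertex.

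Let $Z$ be $Z_\ell$, or $S$ inside $\Gamma$. For spacetime domains $O\Subset O'$,
$$\|z\|_{H^1(O)}\lesssim\|z\|_{L^2(O')}+\|Zz\|_{L^2(O')}+\|\Box z-Vz\|_{H^{-1}(O')}. \tag{2.6}$$
Here either $V=0$, or $z\in H^1$ and $V$ is small in $L^{(N+1)/2}$. Indeed, $\Box$ minus a multiple of $Z^2$ is elliptic, and $H^1(\mathbb R^{1+N})\subset L^q$. Localization and Lorentz invariance show that the smallness threshold is universal.

**Lemma 2.1.** *Let $u_n$ be solutions, uniformly bounded in $\mathcal H$. Let $(\Omega,Z)$ be $(\mathbb R^{1+N},Z_\ell)$ or $(\Gamma,S)$. Suppose that the domains of the $u_n$ exhaust $\Omega$ and that $Zu_n\to0$ in $L^2_{\rm loc}(\Omega)$. After extraction:*

- *$u_n$ converges weakly to a $C^2$ solution $U$ on $\Omega$ with $ZU=0$;*
- *outside finitely many integral lines of $Z$, the convergence holds locally in $L^m$ and in $C_t\mathcal H$;*
- *if $(t,x)$ lies on one of these lines and $r>0$, then $\int_{B(x,r)}e_+(u_n(t))>\delta_0$ for large $n$.*

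*Proof.* The weak limit solves an elliptic equation with critical nonlinearity, so it is $C^2$ [20, Appendix B]. Let $\mathsf m^{\mu\nu}$ and $\mathsf n$ be the defect measures of $\partial^\mu u_n\partial^\nu u_n$ and $|u_n|^{2^*}$. By (2.2), $\operatorname{tr}_{\mathfrak g}\mathsf m=\mathsf n$, and $\mathsf m-\mathfrak g\,\mathsf n/N$ is divergence free.

The nonnegative matrix $\mathsf m$ annihilates the timelike direction of $Z$, so $|\mathsf m|\lesssim\mathsf n$ locally. Contracting the conservation law with that direction gives $Z_\ell\mathsf n=0$, respectively $\partial_t\mathsf n+\operatorname{div}(x\mathsf n/t)=0$. Thus $\mathsf n=dt\otimes\mathsf n_t$, where the finite measure $\mathsf n_t$ is transported along the lines.

Remove the lines whose mass exceeds a sufficiently small, locally uniform threshold. They form a locally finite family. Near any other point, the time average of the local energy is small, so (F3) bounds $u_n$ in $L^m$. Since $m>2^*$, we get $\mathsf n=0$ there, and hence $\mathsf m=0$. Strong convergence on a time slice and (F2) give the stated convergence.

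If the last assertion failed, (F3) would give $\mathsf n=0$ near a point of a removed line, which is impossible. That assertion also bounds the number of lines. ∎

## 3. Monotonicity in the presence of radiation

### 3.1. Linear estimates

For large $N$ the nonlinearity is too rough for Lipschitz estimates at the energy level. We estimate differences at the $H^{1/2}$ level and recover the other half derivative from the scaling symmetry.

For a field $z$ and a source $G$, put $z^h=e^{\alpha h}z(e^h\cdot)$ and $G^h=e^{(\alpha+2)h}G(e^h\cdot)$. Put $D_hz=z^h-z$, and likewise for $G$. Define the blocks
$$\mathcal D_j=\{t\ge0,\ e^j\le t+|x|<e^{j+1}\}.$$
A *normalized* norm of $z$ on $\mathcal D_j$ is the corresponding norm of $z^j$ on $\mathcal D_0$. Let $\|z\|_j$ and $\|G\|'_j$ be the normalized $L^q$ and $L^{q'}$ norms. Let $\mathcal X$ and $\mathcal X'$ be their $\ell^2$ sums.

For functions supported in $|x|\le3t$, the symbol $H^{\pm1/2}$ refers to the norm of $t^\alpha z$, or of $t^{\alpha+2}G$, in the variables $(\log t,y)$. Put $\mathcal N=\mathcal X'+H^{-1/2}$. For any of these norms, set
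$$[z]^2=\int_{-2}^2\|D_hz\|^2\,\frac{dh}{h^2}.$$
If $\omega$ is the frequency dual to $\log t$, then $\int_{-2}^2|e^{ih\omega}-1|^2h^{-2}dh\simeq\min(\omega^2,|\omega|)$. Plancherel's theorem gives, in these variables,
$$\|Sz\|_{L^2}\lesssim[z]_{H^{1/2}},\qquad [z]_{H^{1/2}}^2\lesssim\|Sz\|_{L^2}\|z\|_{H^1},\qquad [G]_{H^{-1/2}}\lesssim\sup_{|h|\le2}\|D_hG\|_{L^2}. \tag{3.1}$$

Let $\Box^{-1}$ be the retarded solution operator. Fix a cutoff $\zeta(y)$ that equals $1$ on $|y|\le2$ and is supported in $|y|<3$.

**Lemma 3.1.** *For $G$ supported in $t\ge0$,*
$$\|\Box^{-1}G\|_{\mathcal X}+\|\zeta\,\Box^{-1}G\|_{H^{1/2}}\lesssim\|G\|_{\mathcal N}.$$
*The contribution of block $i$ of $G$ to block $j$ of the solution carries a factor $e^{-|j-i|/2}$.*

*Proof.* Take $i=0$. The Strichartz estimates [17] bound the solution in $L^q\cap L^\infty(\dot H^{1/2}\times\dot H^{-1/2})$ when the source lies in $L^{q'}+L^1\dot H^{-1/2}$.

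A compactly supported element of $H^{-1/2}(\mathbb R^{1+N})$ can be written as $G'+\partial_tG''$, with $G'\in L^2H^{-1/2}$ and $G''\in L^2H^{1/2}$ compactly supported. So it too produces a solution in $L^q\cap H^{1/2}_{\rm loc}$, whose data after the source has ended lie in $\dot H^{1/2}\times\dot H^{-1/2}$.

Normalizing on $\mathcal D_j$ gives the factor $e^{-j/2}$. The solution vanishes on $\mathcal D_j$ for $j<-C$, since $t+|x|$ is nondecreasing along future causal curves. Now sum in $i$. ∎

For a small solution $v$ and a fixed $\beta<1$, let $\eta_j$ be the sum of $\|v\|_j$, $[v]_j$, and the normalized norms of $Sv$ in $L^2(\mathcal D_j\cap\Gamma)$ and of $v$ in $H^1(\mathcal D_j\cap\{|y|\le\beta\})$. Let $a_i$ be the $L^2$ norm of $(\partial v,v/|x|)(0)$ on $e^{i-1}\le|x|\le e^{i+1}$.

**Lemma 3.2.** *We have $\eta_j\lesssim_\beta\sum_ie^{-|j-i|/4}a_i$. In particular, $\|\eta_j\|_{\ell^2}\lesssim_\beta\|\vec v(0)\|_{\mathcal H}$. If $\phi$ is a free wave, the normalized $H^1$ norms of $v-\phi$ on $\mathcal D_j\cap\{|y|\le\beta\}$ have $\ell^2$ norm*
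$$\lesssim_\beta\|\vec v(0)-\vec\phi(0)\|_{\mathcal H}+\|\vec v(0)\|_{\mathcal H}^p.$$

*Proof.* Cut the data into annular pieces. Let $a_i(h)$ be the normalized $H^{1/2}\times H^{-1/2}$ norm of $D_h$ applied to the $i$-th piece. Plancherel's theorem in $\log|x|$ gives $\int_{-2}^2 a_i(h)^2h^{-2}dh\lesssim a_i^2$. By the proof of Lemma 3.1 and (2.1),
$$\|D_hv\|_j\lesssim\sum_ie^{-|j-i|/2}\big(a_i(h)+\|v\|_{L^m}^{p-1}\|D_hv\|_i\big).$$
The left side is bounded in $j$. Iterating the inequality removes the last term, at the price of replacing $\frac12$ by $\frac14$. This bounds $[v]_j$, and the same argument bounds $\|v\|_j$.

The $H^{1/2}$ part of Lemma 3.1 and (3.1) then bound $Sv$, and (2.6) gives the $H^1$ bound. For $v-\phi$, apply the same linear estimates with $\|f(v)\|_{\mathcal X'}+[f(v)]_{\mathcal X'}\lesssim\|\vec v(0)\|_{\mathcal H}^p$. ∎

### 3.2. The monotonicity formula

Let $\chi\in C_c^\infty(B)$ take values in $[0,1]$ and equal $1$ near a compact set $K$. Put
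$$\Sigma=\overline{\{0<\chi<1\}},\qquad \Omega=\{t>0,\ |x|\le2t,\ x/t\notin K\}.$$
Consider sequences $0<T<R$, $u$, $v$, with the index $n$ suppressed. Here $v$ is a small solution and $u$ is a solution for $T\le t\le R$. We assume that $u$ also solves (1.1) on $\Omega'=\Omega\cap\{10^{-3}T\le t\le10^3R\}$, with uniformly bounded energy norms. Fix $\beta$ with $\operatorname{supp}\chi\subset\{|y|<\beta\}$. Let $\eta^2$ be the sum of $\eta_j^2$ over the blocks that meet $\Omega'$.

**Proposition 3.3.** *There are $\delta_\chi,C_\chi>0$ and an absolute constant $C_0$ with the following property. Put $d=u-v$, and assume:*

1. *$d=0$ on $\Omega'\setminus\Gamma$;*
2. *$\|u\|_{L^m}+\|v\|_{L^m}\le\delta\le\delta_\chi$ on every set $\Omega'\cap\Gamma\cap\{\tau\le t\le2\tau\}$;*
3. *$\iint_{\Omega'\cap\{t\notin[T,R]\}}\big(d^2+|Sd|^2+1_\Sigma\,t^2|\partial d|^2\big)t^{-3}\,dx\,dt\to0$.*

*Then*
$$H_\chi(R)-H_\chi(T)+\tfrac18b^2\le C_0\Theta+C_\chi\delta^{p-1}\eta^2+o(1), \tag{3.2}$$
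*where, with both integrals taken over $T\le t\le R$,*
$$b^2=\iint^{\mathbb H}_{\operatorname{supp}\chi}u_s^2,\qquad \Theta=\iint^{\mathbb H}_\Sigma\big(v_s^2+|\nabla\chi|^2|\nabla v|^2+|\Delta\chi|^2v^2\big).$$

The amplitude of $u$ on $\Sigma$ need not be square summable over scales. We compare $u$ with a family of self-similar solutions, whose flux is an exact derivative.

*Proof.* Constants may depend on $\chi$. Put
$$\varepsilon=\delta^{p-1},\qquad A_1=b+\eta+o(1),\qquad A_2=\varepsilon A_1+o(1).$$
Choose cutoffs $\chi_0(y),\chi_1(y)$ with values in $[0,1]$ such that $\chi_0=0$ near $K$, $\chi_0=1$ on $\operatorname{supp}\chi_1$, and $\chi_1=1$ near $\overline{\{\chi<1\}}$. Choose $\theta(t)$ equal to $1$ on $[T/10,10R]$ and supported in $[T/20,20R]$.

Let $W=\theta\chi_0d$, extended by zero outside $\Gamma$. By (1), $\Box W=G_1+G_2$, where
$$G_1=\theta(\chi_0-\chi_1)(f(u)-f(v))+[\Box,\chi_0](\theta d),$$
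$$G_2=\theta\chi_1(f(u)-f(v))+G_0,\qquad G_0=\chi_0(2\theta'd_t+\theta''d).$$
Put $W_i=\Box^{-1}G_i$, so that $W=W_1+W_2$. The source $G_1$ is supported over a compact subset of the interior of $\{\chi=1\}$.

**Step 1: scale derivatives.** Apply (2.6) to $D_hu$ and $D_hv$ near $\operatorname{supp}\nabla\chi_0$. Where $\theta$ varies, apply it also to $d$ and use (3). This gives
$$\sup_{|h|\le2}\big\|D_h[\Box,\chi_0](\theta d)\big\|_{L^2}\lesssim A_1 .$$
Write $G_0$ as $2\partial_t(\chi_0\theta'd)$ plus a multiple of $d$. By (3), the energy bound and (3.1),
$$\|G_0\|_{H^{-1/2}}+[G_0]_{H^{-1/2}}\to0.$$
For $t\notin[T,R]$, interpolation between $L^2$ and $L^m$ gives $d\to0$ in normalized $L^q$. So (2.1) gives, for $i=0,1$,
$$\big\|D_h\big(\theta\chi_i(f(u)-f(v))\big)\big\|_{\mathcal X'}\lesssim\varepsilon\big(\|D_hW\|_{\mathcal X}+\|1_{\Omega'}D_hv\|_{\mathcal X}\big)+|h|\,o(1).$$
Apply Lemma 3.1 to $D_hW$ and absorb the first term. With (3.1) we get $[W]_{\mathcal X}\lesssim A_1$, and therefore $[G_i]_{\mathcal N}\lesssim A_i$. Thus
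$$\|SW_i\|_{L^2(\Gamma)}\lesssim A_i\quad(i=1,2),\qquad \int_{-2}^2\|D_hG_1\|_{\mathcal X'}^2\,dh\lesssim A_1^2. \tag{3.3}$$
All $L^2$ norms in this step are taken in the variables $(\log t,y)$.

**Step 2: self-similar solutions.** Let $\varphi$ be a bump function of integral $1$ supported in $[-\frac12,\frac12]$. Let $\bar G_\sigma$ be homogeneous of degree $-\alpha-2$ and equal at $t=1$ to $\int\varphi(h-\sigma)G_1^h\,dh$. By (3.3),
$$\int\big(\|\partial_\sigma\bar G_\sigma\|'_0\big)^2d\sigma+\sum_j\big(\|G_1-\bar G_j\|_j'\big)^2\lesssim A_1^2. \tag{3.4}$$
We look for a homogeneous solution of
$$U_\sigma=U_{1,\sigma}+U_{2,\sigma},\qquad U_{1,\sigma}=\Box^{-1}\bar G_\sigma,\qquad U_{2,\sigma}=\Box^{-1}\big(\chi_1f(U_\sigma)\big).$$
By (2.5), this is a Dirichlet problem on $B$ for the profile $\psi_\sigma=\psi_{1,\sigma}+\psi_{2,\sigma}$.

The profile of $\bar G_\sigma$ is $O(\delta)$ in $L^{m/p}+W^{-1,m}$, because the derivative in $\log t$ can be moved onto $\varphi$. The Dirichlet Green operator maps this space into $L^m\cap H_0^1$. A contraction argument gives $\psi_\sigma$ with $\|\psi_\sigma\|_{L^m}\lesssim\delta$, and $\psi_\sigma=0$ for large $|\sigma|$. The $H_0^1$ estimate for differences and (3.4) give
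$$\int\|\partial_\sigma\psi_{i,\sigma}\|_{H_0^1}^2\,d\sigma\lesssim A_i^2. \tag{3.5}$$

**Step 3: comparison.** For homogeneous sources $g_j$, the exponential factor in Lemma 3.1 gives
$$\sum_j\|\Box^{-1}(G-g_j)\|_j^2\lesssim\sum_j\big(\|G-g_j\|_j'\big)^2+\sum_j\big(\|g_{j+1}-g_j\|_0'\big)^2.$$
Let $x_i$ be the $\ell^2$ norm in $j$ of $\|W_i-U_{i,j}\|_j$. Taking $g_j=\bar G_j$ gives $x_1\lesssim A_1$.

Next, $|f(u)-f(v)-f(d)|\lesssim(|u|+|v|)^{p-1}|v|$, so
$$\|G_2-\chi_1f(W)\|_{\mathcal N}\lesssim\varepsilon\eta+o(1).$$
Taking $g_j=\chi_1f(U_j)$ and using (3.5) gives $x_2\lesssim\varepsilon(x_1+x_2)+A_2$. The $x_i$ are finite, so $x_2\lesssim A_2$.

Near $\Sigma$ the function $W_1-U_{1,j}$ is a free wave, and the source of $W_2-U_{2,j}$ has just been estimated. So (2.6) and (3.3) upgrade both bounds to $H^1$ over $\Sigma$. Put $\bar U_i(X)=U_{i,\log\varrho}(X)$. Using (3.5) once more,
$$\iint^{\mathbb H}_\Sigma\Big(|\partial_sW_i|^2+\sum_{k=0}^1\big(|\nabla^k(W_i-\bar U_i)|^2+|\nabla^k\partial_s\bar U_i|^2\big)\Big)\lesssim A_i^2. \tag{3.6}$$

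**Step 4: the flux of $W$.** Put $\mathcal F(z)=\iint^{\mathbb H}z_s\nabla\chi\cdot\nabla z$.

The function $w_\sigma=\varrho^\alpha U_\sigma\in H^1(\mathbb H^N)$ solves $Pw_\sigma=f(w_\sigma)$ near $\operatorname{supp}(1-\chi)$. Testing with $(1-\chi)\partial_\sigma w_\sigma$ gives
$$\int\partial_\sigma w_\sigma\,\nabla\chi\cdot\nabla w_\sigma=\frac d{d\sigma}\int(1-\chi)\Big(\tfrac12|\nabla w_\sigma|^2-\tfrac{N(N-2)}8w_\sigma^2-F(w_\sigma)\Big).$$
Hence $\mathcal F(\bar U_1+\bar U_2)=0$. The same computation without $F$ gives $\mathcal F(\bar U_1)=0$.

Integration by parts in $s$ gives
$$\mathcal F(z)-\mathcal F(\bar z)=\iint^{\mathbb H}\big(z_s\nabla\chi\cdot\nabla(z-\bar z)-(z-\bar z)\nabla\chi\cdot\nabla\bar z_s\big).$$
Apply this to $(W,\bar U_1+\bar U_2)$ and to $(W_1,\bar U_1)$, and subtract. By (3.6), $|\mathcal F(W)-\mathcal F(W_1)|\lesssim A_1A_2$.

Multiply $W_1$ by a cutoff in $y$ that vanishes near $\operatorname{supp}G_1$ and equals $1$ near $\operatorname{supp}(1-\chi)$. By (2.6), the product corresponds to a retarded solution of $(\partial_s^2+\partial_s+P)w=g$ with $g\in L^2(\mathbb R\times\mathbb H^N)$. Since $P\ge\frac14$, the Fourier transform in $s$ gives $w\in H^1(\mathbb R\times\mathbb H^N)$. The energy identity with weight $1-\chi$ then reads $\mathcal F(W_1)=\iint^{\mathbb H}(1-\chi)|\partial_sW_1|^2$. Therefore
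$$\mathcal F(W)\ge\iint^{\mathbb H}_\Sigma(1-\chi)W_s^2-CA_1A_2. \tag{3.7}$$

**Step 5: conclusion.** Over $\Sigma$ we have $u=W+v$ for $T\le t\le R$, and $W\to0$ in $H^1$ at other times. Integrating one cross term by parts,
$$\iint^{\mathbb H}_{T\le t\le R}u_s\nabla\chi\cdot\nabla u=\mathcal F(W)+\iint^{\mathbb H}_{T\le t\le R}\big(W_s(2\nabla\chi\cdot\nabla v+v\Delta\chi)+v_s\nabla\chi\cdot\nabla v\big)+o(1).$$
The last integral is at most $\frac14b^2+C\Theta$ in absolute value, with $C$ absolute. On $\Sigma$ we also have $\chi u_s^2+(1-\chi)W_s^2\ge\frac12u_s^2-v_s^2$. Insert these bounds and (3.7) into (2.4). For small $\delta$ we have $CA_1A_2\le\frac18b^2+C_\chi\varepsilon\eta^2+o(1)$, and (3.2) follows. ∎

## 4. Rigidity and resolution of clusters

Fix $|\ell|<1$; constants may depend on $\ell$. Put $Z=Z_\ell$, $\gamma=(1-|\ell|^2)^{-1/2}$ and $e_\ell=e+u_t\,\ell\cdot\nabla u$.

A *cluster* is a sequence $(u_n,R_n)$ of solutions, uniformly bounded in $\mathcal H$, and of radii, with the following property. For every $A>1$, the solution $u_n$ is eventually defined on $|t|\le AR_n$, and
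$$\sup_{|t|\le AR_n}\int_{R_n/A\le|x-\ell t|\le AR_n}e_+(u_n(t))\,dx\to0 .$$

**Proposition 4.1.** *There are $\kappa,\delta_1>0$ with the following property. Let $(u_n,R_n)$ be a cluster with $R_n\to\infty$ and*
$$\sup_{|t|\le R_n}\int_{1+\kappa|t|\le|x-\ell t|\le R_n}e_+(u_n(t))\,dx\le\delta_1. \tag{4.1}$$
*Then $Zu_n\to0$ in $L^2_{\rm loc}(\mathbb R^{1+N})$. Moreover, for every $\epsilon>0$,*
$$\lim_{A\to\infty}\limsup_n\sup_{|t|\le R_n}\int_{\max(A,\epsilon|t|)\le|x-\ell t|\le R_n}e_+(u_n(t))\,dx=0. \tag{4.2}$$

*Proof.* We may pass to subsequences, and we often suppress $n$. At $t=0$ put $\hat e=e_++u^2/|x|^2$ and
$$I(T)=\int_{|x|<4T}\frac{|x|^2}{T^2}\,\hat e,\qquad Y(T)=\int_{4T<|x|<R}\hat e,\qquad \mathcal E_n(T)=\int_{|x|<R}\min\Big(\frac{|x|^2}{T^2},1\Big)\hat e .$$

**Step 1: the two-vertex inequality.** We claim that, for any sequence $2/\kappa\le T=o(R)$,
$$Y(T)+\sum_\pm T^{-3}\int_{0\le\pm t\le T}\int_{|x-\ell t|\le4\kappa T}|Su\pm TZu|^2\lesssim I(T)+o(1). \tag{4.3}$$

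Place the vertex at $-T(1,\ell)$. Then $y-\ell=(x-\ell t)/(t+T)$, and the scaling operator is $S+TZ$. Let $K=\{|y-\ell|\le4\kappa\}$. Let $\chi$ be a fixed smooth function of $\log|y-\ell|/\log\kappa$, equal to $1$ for $|y-\ell|\le\kappa^{3/4}$ and to $0$ for $|y-\ell|\ge\kappa^{1/2}$. For $N\ge4$,
$$\int_\Sigma\big(1+|\nabla\chi|^2+|\nabla^2\chi|^2\big)dy\lesssim|\log\kappa|^{-1}. \tag{4.4}$$

Cut off $\vec u(0)$ to $\kappa T/2\le|x|\le2\cdot10^4R$, leaving it unchanged on $\kappa T\le|x|\le10^4R$. Let $v$ be the resulting small solution, and put $a=\|\vec v(0)\|_{\mathcal H}$. Then
$$a^2\le CY+C_\kappa I+o(1).$$

Apply Proposition 3.3 between the times $t=0$ and $t=R$, replacing $u$ by $v$ on $\Omega\cap\{t<0\}$. Its hypotheses hold for the following reasons.

- Hypothesis (1) follows from finite speed of propagation.
- Hypothesis (2) follows from (4.1), the cluster property and (F3). For fixed $\kappa$, we have $\delta\to0$ as $\delta_1\to0$.
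- Hypothesis (3) is trivial at the lower end. At the upper end $u\to0$ by the cluster property. There $v$ satisfies the required bounds by Lemma 3.2, since its data at the vertex time tend to zero on every annulus $|x|\simeq R$.

*Estimate of $\Theta$.* By (F3), the times $0\le t\le T$ contribute at most $C_\kappa I$. For later times we use the absence of radiation in the past. By (F3) and the cluster property,
$$\|v(\pm R)\|_{\mathcal H(|x|>R+\kappa T)}\to0. \tag{4.5}$$
So there is a free wave $\phi$ whose data $(\phi_0,\phi_1)$ at time $-R$ are supported in $|x|\le R+\kappa T$, and which satisfies $\sup_t\|\vec v-\vec\phi\|_{\mathcal H}\lesssim a^p+o(1)$. By Lemma 3.2, $v-\phi$ contributes at most $C_\kappa a^{2p}+o(1)$ to $\Theta$.

Let $T\le t\le R$ and $y\in\operatorname{supp}\chi$. If $|x'|=R+\kappa T-\sigma$ with $\sigma\ge0$, then $t+R-|x-x'|\gtrsim t+\sigma$. For odd $N$, Huygens' principle gives $\phi=0$ near $(t,x)$.

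For even $N$, the fundamental solution is $c_N((t+R)^2-|x-x'|^2)^{-(N-1)/2}$. Its derivatives of order $k$ are $O(R^{-(N-1)/2}(t+\sigma)^{-(N-1)/2-k})$. Let $g(\sigma)$ be the $L^2$ norm of $(\phi_1,\phi_0/\sigma)$ on the sphere $|x'|=R+\kappa T-\sigma$. Hardy's inequality gives $\|g\|_{L^2}\lesssim a$, and
$$t^{\alpha+k-1/2}|\partial^k\phi(t,x)|\lesssim\int_0^\infty\frac{g(\sigma)}{t+\sigma}\,d\sigma\qquad(k=0,1).$$
By Hilbert's inequality, the right side is $O(a)$ in $L^2(dt)$. Together with (4.4), this gives in all dimensions
$$\Theta\le\big(C|\log\kappa|^{-1}+C_\kappa a^{2p-2}\big)a^2+C_\kappa I+o(1). \tag{4.6}$$

*The boundary terms.* Let $H^+(t)$ be the functional just used. Let $H^-(t)$ be the same functional for $u(-t,-x)$, which satisfies the same hypotheses. Put $\varrho_\pm=(T^2-|\ell T\pm x|^2)^{1/2}$. Since $\chi$ is even about $\ell$, the sum $H^+(0)+H^-(0)$ is the integral of $\chi(\ell+x/T)$ times
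$$Te_\ell\Big(\frac1{\varrho_+}+\frac1{\varrho_-}\Big)+u_t(x\cdot\nabla u+\alpha u)\Big(\frac1{\varrho_+}-\frac1{\varrho_-}\Big)+O\Big(\frac{u^2}{T^2}\Big)=2\gamma e_\ell+O\Big(\frac{|x|^2}{T^2}\hat e\Big).$$
At time $R$ the energy is concentrated at $y=\ell+o(1)$. Conservation of $e_\ell$, with a cutoff in $(x-\ell t)/R$, gives $H^\pm(R)=\gamma\int_{|x|<R}e_\ell(0)+o(1)$. Therefore
$$\sum_\pm\big(H^\pm(R)-H^\pm(0)\big)\ge2\gamma\int_{4T<|x|<R}e_\ell(0)-C_\kappa I-o(1)\ge cY-C'_\kappa I-o(1).$$
The last step uses $e_\ell\ge\frac12(1-|\ell|)|\partial u|^2-F(u)$, the Hardy and Sobolev inequalities, and the smallness in (4.1). The constant $c>0$ does not depend on $\kappa$.

Add the two inequalities (3.2) and use (4.6). Choose $\kappa$, and then $\delta_1$, so small that the multiples of $Y$ on the right are absorbed. This proves (4.3). From now on $\kappa$ is fixed.

**Step 2: decay at some rate.** After extraction, $\mathcal E(T)=\lim_n\mathcal E_n(T)$ exists for dyadic $T$. We have
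$$\mathcal E_n(4T)=\tfrac1{16}I(T)+Y(T),\qquad \mathcal E_n(4T)-\mathcal E_n(8T)\ge\tfrac3{64}I(T).$$
By (4.3), $\mathcal E(8T)\le(1-c)\mathcal E(4T)$. Thus there is $\vartheta>0$ such that
$$\mathcal E(AT)\lesssim A^{-\vartheta}\mathcal E(T)\qquad(A\ge1,\ T\text{ large}). \tag{4.7}$$
Using (4.3) with $T/\kappa$ and with $2T/\kappa$ controls $Su$ and $Zu$ separately. Integration along $Z$ from $t=0$ then controls $u$. Hence
$$\iint_{|t|,|x|\le T}\Big(\frac{|Zu|^2}T+\frac{|Su|^2+u^2}{T^3}\Big)\lesssim\mathcal E_n(T)+o(1). \tag{4.8}$$

To prove (4.2), take $A_n\to\infty$ and $|t_n|\le R_n$, and put $T_n=\max(A_n,|t_n|)$. If $T_n\gtrsim R_n$, use the cluster property. Otherwise we may assume $T_n=o(R_n)$, and (4.7) gives $\mathcal E_n(cT_n)\to0$ for every $c>0$. Rescale by $T_n$, and apply (4.8) and Lemma 2.1. The limit is zero. The only possible exceptional line is $x=\ell t$, since at time $0$ no energy remains away from the origin. This treats $|x-\ell t_n|\le10T_n$. The remaining region is handled by (F3) from time $0$.

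**Step 3: $\mathcal E(T)\lesssim1/T$.** Suppose not. Choose dyadic $T_k\to\infty$ such that $2T_k\mathcal E(2T_k)$ tends to infinity and is the maximum of $T\mathcal E(T)$ over dyadic $T\in[1,2T_k]$. Then
$$\mathcal E(2T_k)\ge\tfrac12\mathcal E(T_k). \tag{4.9}$$
Put $U_k=\mathcal E(T_k)^{-1/2}T_k^\alpha u_{n_k}(T_k\cdot)$. Here $n_k$ is so large that all errors $o(1)$ at dyadic scales up to $kT_k$ are $o(\mathcal E(T_k))$. By (4.7) and (4.8),
$$\limsup_k\iint_{|t|,|x|\le A}\big(|ZU_k|^2+A^{-2}U_k^2\big)\lesssim A^{1-\vartheta}. \tag{4.10}$$
Let $U$ be a weak limit of $U_k$, and let $\mathfrak l$ be the line $x=\ell t$.

Off $\mathfrak l$, the potential $\Box U_k/U_k$ tends to zero in $L_{\rm loc}^{(N+1)/2}$, by (4.2) and (F3). So (2.6) gives, for compact $O$ disjoint from $\mathfrak l$ and $A\ge1$,
$$\limsup_k\iint_{AO}|\partial U_k|^2\lesssim_OA^{1-\vartheta}. \tag{4.11}$$
By (F2) and (F3), locally off $\mathfrak l$ the function $U_k$ is a free wave plus $o(1)$ in $C_t\mathcal H$.

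*The convergence is strong off $\mathfrak l$.* There the microlocal defect measure of $\partial(U_k-U)$ is carried by null directions and is invariant under the null geodesic flow [14]. A null line meets $\mathfrak l$ at most once. So if the measure were nonzero, a piece of positive mass could be transported for all positive times, or for all negative times, without meeting $\mathfrak l$. It would give mass $\gtrsim A$ to $AO$ for a fixed compact set $O$ disjoint from $\mathfrak l$. This contradicts (4.11). Hence $U_k(0)\to U(0)$ in $\mathcal H$ on compact subsets of $\mathbb R^N\setminus\{0\}$.

*Identification of $U$.* Use the rest frame $(t',x')$ of $\mathfrak l$. If $N\ge4$, cutoffs as in (4.4) show that $\mathfrak l$ is removable for free waves in $L^2_{\rm loc}$. Then $\partial_{t'}U$ is a free wave on all of spacetime, and its squared $L^2$ norm on balls of radius $A$ is $o(A)$. Mollification and the local energy inequality show that it vanishes. So $U$ is harmonic, and (4.10) gives $U=0$.

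If $N=3$, the same argument applies to the nonradial part of $U$, because test functions with zero spherical means are $O(|x'|)$. For the radial part, $r\partial_{t'}U=g_1(t'+r)+g_2(t'-r)$ on $r=|x'|>0$. The bound $o(A)$ forces $g_1$ and $g_2$ to be constants with sum zero. Thus $U=c_*/|x'|$.

We show that $c_*=0$. Let $\Phi(r)$ be $r$ times the mean of $u(0)$ on $|x|=r$. Use (4.5) with $\kappa T=\rho$, and approximate $v$ by a free wave using (F2). For a radial free wave $z$, the quantity $(\partial_t\mp\partial_r)(rz)$ is constant along $r\mp t=\text{const}$. It follows that $\|\Phi'\|_{L^2(\rho,2\rho)}\lesssim\mathcal E(\rho)^{5/2}+o(1)$. Hence
$$|\Phi(T_k)|\lesssim1+\sum_{1\le\rho\le T_k,\ \rho\text{ dyadic}}(\rho\,\mathcal E(\rho))^{1/2}\mathcal E(\rho)^2=o\big((T_k\mathcal E(T_k))^{1/2}\big),$$
by the choice of $T_k$, (4.7) and dominated convergence. So $U(0)$ has mean zero on the unit sphere, and $c_*=0$.

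Thus $U=0$ in every dimension. Now split the integral defining $\mathcal E_{n_k}(2T_k)/\mathcal E(T_k)$. The region $|x|<T_k$ contributes at most $\frac14+o(1)$. The region $T_k<|x|<AT_k$ contributes $o(1)$. The rest contributes $O(A^{-\vartheta})$. This contradicts (4.9).

**Step 4: the virial identity.** By (4.8) and Step 3, any weak limit $\mu$ of $|\partial_{t'}u_n|^2$ is a finite measure on spacetime. With $\Lambda=x'\cdot\nabla'+\alpha$, we also have $\limsup_n\iint_{|t|,|x|\le T}|\Lambda u_n|^2\lesssim T^2$. By (2.2),
$$\partial_{t'}(u_{t'}\Lambda u)+u_{t'}^2=\operatorname{div}'\Big(\Lambda u\,\nabla'u+x'\big(\tfrac12u_{t'}^2-\tfrac12|\nabla'u|^2+F(u)\big)\Big).$$
Test this with standard cutoffs in $t'/T$ and $x'/(AT)$, where $A$ is large. We obtain
$$\mu\{|t'|,|x'|<T\}\lesssim A\,\mu\{|t'|\ge T\}^{1/2}+\limsup_n\iint_{|t'|\le2T,\ AT\le|x'|\le2AT}\Big(e_++\frac{u^2}{|x'|^2}\Big).$$
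The last region lies in the domain of dependence of an annulus $|x|\simeq AT$ at $t=0$. There $u$ is a free wave of energy $O((AT)^{-1})$, plus $O((AT)^{-p/2})$ in $L^\infty\mathcal H$. The energies of a free wave in the two frames are comparable. So the last term is
$$\lesssim A^{-1}+(AT)^{1-p}+(AT)^{1-2^*/2}.$$
Let $T\to\infty$ and then $A\to\infty$. This gives $\mu=0$. ∎

**Proposition 4.2.** *For any cluster, after extraction,*
$$\Big\|\vec u_n(0)-\sum_{j=1}^J\vec Q^j[\ell,\lambda_n^j,a_n^j]\Big\|_{\mathcal H(|x|<R_n)}\to0,$$
*where $\lambda_n^j+|a_n^j|=o(R_n)$ and the parameters are orthogonal as in Theorem 1.*

*Proof.* Let $E_*=\lim\int_{|x|<R_n}e_+(u_n(0))$. We use induction on $\lfloor E_*/\delta_0\rfloor$.

Suppose first that $E_*\le\delta_2$, for a small constant $\delta_2\le\delta_1$. By (F3), condition (4.1) holds after any rescaling. Rescale by a factor so small that $R_n\to\infty$ and the energy at time $0$ tends to zero on every fixed ball. Then (4.2) gives $E_*=0$, and we take $J=0$.

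Now let $E_*>\delta_2$. Call $(a,\rho)$ *admissible* if
$$\sup_{|t|\le R_n}\int_{|x-a-\ell t|\ge\rho+\kappa|t|,\ |x-\ell t|\le R_n}e_+(u_n(t))\le\delta_2/2 .$$
At time $0$, an admissible ball $B(a,\rho)$ contains energy at least $\delta_2/2$ within $|x|<R_n$. So the infimum of the admissible radii is positive. By the cluster property it is $o(R_n)$. Choose an admissible pair $(a_n,\rho_n)$ with $\rho_n$ at most twice the infimum; then $a_n=o(R_n)$. Translate and rescale so that $(a_n,\rho_n)=(0,1)$.

Proposition 4.1 and Lemma 2.1 give a limit $U$, which is zero or a travelling wave. They also give exceptional lines through points $(0,z_1),\dots,(0,z_k)$.

We cannot have both $U=0$ and $k\le1$. In that case, take $z=z_1$, or $z=0$ if $k=0$. Local strong convergence and (4.2) would make $(z,\frac14)$ admissible, contrary to the choice of $\rho_n$.

Choose $r_n\to0$ slowly. Each $(u_n(\cdot,z_i+\cdot),r_n)$ is a cluster. By (4.2) and Lemma 2.1, $u_n(0)-U(0)\to0$ in $\mathcal H$ on $B(0,R_n)\setminus\bigcup_iB(z_i,r_n)$. Each line carries energy at least $\delta_0$, and so does $U$ if it is nonzero. Hence each new cluster has energy at most $E_*-\delta_0$.

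Apply the induction hypothesis to these clusters, and add $U$ if it is nonzero. The new scales are $o(r_n)$ and the $z_i$ are distinct, so the parameters are orthogonal. ∎

## 5. The solution at the scale of the light cone

Let $u$ be as in Theorem 1. We first put the two cases into a common form.

If $T_+=\infty$, the data are small outside a large ball. After a time translation, (F3) gives a small solution $v$ with $u=v$ for $|x|\ge t$. Put $t_\infty=\infty$.

If $T_+<\infty$, call $x$ *singular* if $\liminf_{t\to T_+}\int_{B(x,\rho)}e_+\ge\delta_0$ for every $\rho>0$. There are finitely many singular points. Near every other point, and near infinity, (F3) shows that $u$ agrees with a small solution up to time $T_+$. So $\vec u(t)$ has a weak limit $\vec u_{\rm rad}$, and the convergence is strong outside any neighbourhood of the singular set.

Fix a singular point $x_*$ and change variables by $(t,x)\mapsto(T_+-t,x_*-x)$. Let $v$ be a small solution whose data at $t=0$ agree near the origin with the limiting data. Then $u=v$ on $t\le|x|\le r_0-t$ for some $r_0>0$. Put $t_\infty=0$.

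In this section, $o(1)$ refers to the limit as the time tends to $t_\infty$. In both cases the rescalings of $v(t)$ by $t$ tend weakly to zero. For each $\epsilon>0$, the energy of $v$ on $\{|x|\le2t,\ ||x|-t|\ge\epsilon t\}$ tends to zero.

Put $r=|x|$, $d=(u-v)1_\Gamma$, $L=\partial_t+\partial_r$ and $\underline L=\partial_t-\partial_r$. Let $\nabla_\perp$ be the angular part of $\nabla$. Fix a smooth $\varphi\ge0$ of integral $1$ that is positive exactly on $(-1,1)$, and set
$$\langle g\rangle_\tau=\iint\varphi(\log(t/\tau))\,g\,\frac{dx\,dt}t .$$

### 5.1. The boundary of the cone

For $k\in C_c^\infty(\frac12,2)$, put $\|k\|_*=\|k\|_{L^1}+\sup_\sigma|(1-\sigma)k(\sigma)|$. Let $k_1$ be the primitive of $k$ that vanishes near $0$. Let $Y$ be $L$ or $\underline L$, and test $\partial_\mu\mathbb T^{\mu\nu}=0$ with $\varphi\,k_1(r/t)Y_\nu$. Since $t\,\partial^\mu(r/t)=L^\mu+O(|1-r/t|)$, we obtain
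$$\big|\langle k(r/t)\,|Lu|^2\rangle_\tau\big|+\big|\langle k(r/t)\,(|\nabla_\perp u|^2-2F(u))\rangle_\tau\big|\lesssim\|k\|_* . \tag{5.1}$$

Let $k$ be a bump of width $\epsilon$ at $1$. On $r=t$ we have $u=v$, whose normalized $L^2$ trace tends to zero. Integration in $r$ gives $\langle1_{|r-t|\lesssim\epsilon t}\,u^2/t^2\rangle_\tau\lesssim\epsilon^2+o(1)$. The second identity in (2.2) gives
$$\big|\langle k\,(|\nabla_\perp u|^2-Lu\,\underline Lu-|u|^{2^*})\rangle_\tau\big|\lesssim\Big\langle\frac{|u|}t\Big(|k'|\big(|Lu|+\epsilon|\partial u|\big)+k|\partial u|\Big)\Big\rangle_\tau\lesssim\sqrt\epsilon+o(1).$$
By (5.1), $\langle k|Lu\,\underline Lu|\rangle_\tau\lesssim\sqrt\epsilon$. Since $2F(u)=\frac{N-2}N|u|^{2^*}$, comparison with (5.1) bounds both $\langle k|u|^{2^*}\rangle_\tau$ and $\langle k|\nabla_\perp u|^2\rangle_\tau$. The same estimates hold for $v$. Hence
$$\big\langle1_{|r-t|\le\epsilon t}\,(|Ld|^2+|\nabla_\perp d|^2)\big\rangle_\tau\lesssim\sqrt\epsilon+o(1). \tag{5.2}$$

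Let $0<c<\frac14$. Multiply $d$ by a cutoff in $t-r$ that equals $1$ for $t-r\le c\tau$ and $0$ for $t-r\ge2c\tau$. Let $\phi_\tau$ be the free wave with the resulting Cauchy data at time $\tau$. By Hardy's inequality it is bounded in $\mathcal H$, uniformly in $c$. Put
$$\omega_c(\tau)=\int_{(1-2c)\tau<r<\tau}\Big(|Ld|^2+|\nabla_\perp d|^2+(1-r/\tau)^2|\partial d|^2+\frac{d^2}{\tau^2}\Big)(\tau)\,dx .$$
Conservation and coercivity of the conformal energy [15, §6.3] give
$$\int\big(t^2|\nabla_\perp\phi_\tau|^2+(t-r)^2|\partial\phi_\tau|^2+\phi_\tau^2\big)(t)\,dx\lesssim\tau^2\omega_c(\tau)\qquad(t\ge\tau). \tag{5.3}$$

**Lemma 5.1.** *For every $\delta>0$ there are $\omega_0>0$ and $t_0>0$, with $t_0=\infty$ in the global case, such that the following holds. If $\omega_c(\tau)\le\omega_0$ and $\tau$ is close to $t_\infty$, then*
$$\|u\|_{L^m(\tau<t<t_0,\ t-c\tau<r<t)}+\sup_{\tau\le t<t_0}\|(d-\phi_\tau)(t)\|_{\mathcal H(t-c\tau<r<t)}\le\delta. \tag{5.4}$$
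*Moreover,*
$$\lim_{\beta\to1}\limsup_{\tau\to t_\infty}\|u\|_{L^m(\tau\le t\le2\tau,\ \beta t\le r\le t)}=0. \tag{5.5}$$

*Proof.* On the annulus $r\simeq t$, the product form of Sobolev's inequality gives
$$\|g\|_{2^*}\lesssim(\|\nabla g\|_2+\|g/t\|_2)^{1/N}(\|\nabla_\perp g\|_2+\|g/t\|_2)^{1-1/N}.$$
On $r<t/2$, (5.3) controls the whole energy. So $\phi_\tau$ is small in $L^\infty_{t\ge\tau}L^{2^*}$. By interpolation with a Strichartz norm, it is small in $L^m(t\ge\tau)$.

The free evolution of $\vec v(\tau)$ is small in $L^m(\tau<t<t_0)$, by scattering in the global case and by taking $t_0$ small otherwise. Apply (F1) to $\vec v(\tau)+\vec\phi_\tau(\tau)$ and to $\vec v(\tau)$. Finite speed of propagation gives (5.4).

By (5.2), some $\tau'\in[e^{-2}\tau,\tau]$ satisfies $\omega_c(\tau')\lesssim\sqrt c+o(1)$. Taking $c$ small gives (5.5). ∎

### 5.2. Every sequence of times is asymptotically self-similar

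Put $\mathfrak b(\tau)=\int_\tau^{e\tau}\int_{r<t}|Su|^2t^{-3}\,dx\,dt$. Call a sequence $\tau_n\to t_\infty$ *good* if $\mathfrak b(A\tau_n)\to0$ for every $A>0$. Fix $\beta_0<1$ for which the upper limit in (5.5) is finite, and fix $\beta_1\in(\beta_0,1)$. Fix $\chi$ as in §3.2, with $K=\{|y|\le\beta_1\}$.

**Lemma 5.2.** *Let $\tau_n$ be good. After extraction, $\tau_n^\alpha u(\tau_n\cdot)$ converges in $\Gamma$ as in Lemma 2.1, with limit $U=0$ and with exceptional rays in $|y|\le\beta_0$. Its $L^m$ norm on $\{A^{-1}\le t\le A,\ \beta_1t\le r\le t\}$ tends to zero for every $A$.*

*Proof.* The $L^m$ bound excludes rays in $|y|>\beta_0$. The weak limit $U$ has finite energy and vanishes just outside $\Gamma$.

The function $w=\varrho^\alpha U$ solves $Pw=f(w)$ on $\mathbb H^N$. It belongs to $L^2(\mathbb H^N)$ by Hardy's inequality at $r=t$, and to $L^m(\mathbb H^N)$ by the choice of $\beta_0$. So $|w|^{p-1}$ is small in $L^{N/2}$ on distant unit balls, and Caccioppoli's inequality gives $w\in H^1(\mathbb H^N)$.

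By (2.5), $U$ corresponds to a solution $\psi\in H_0^1(B)$ of $-\Delta\psi=f(\psi)$. Pohozaev's theorem for the critical exponent on a ball [20, §III.1] gives $\psi=0$. (Self-similar solutions are also excluded by an elliptic argument in [18].) The last assertion follows from Lemma 2.1 and (5.5). ∎

The next lemma uses a regularized weight, as in [8, 18]. Its errors need not be summable.

**Lemma 5.3.** *There are $c_0>0$ and a bounded function $\mathcal M$ such that*
$$\mathcal M(e\tau)\le\mathcal M(\tau)-c_0\mathfrak b(\tau)+o(1). \tag{5.6}$$
*Along good sequences, $\mathcal M(\tau_n)=\int\varphi(\log(t/\tau_n))H_\chi(t)\,\frac{dt}t+o(1)$.*

*Proof.* Let $\zeta_\epsilon(r/t)$ be a cutoff equal to $1$ for $r/t\le1+\epsilon/8$ and to $0$ for $r/t\ge1+\epsilon/4$. Put
$$\mathcal M_\epsilon(\tau)=\Big\langle\zeta_\epsilon\Big(\frac{te+u_t(x\cdot\nabla u+\alpha d)}{\varrho_\epsilon}-\frac{\alpha td^2}{2\varrho_\epsilon^3}\Big)\Big\rangle_\tau .$$
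For fixed $\epsilon$, this equals $\langle\zeta_\epsilon\mathcal J_\epsilon^0\rangle_\tau+o(1)$. On $\operatorname{supp}\zeta_\epsilon$, (2.3) gives
$$\partial_\mu\mathcal J_\epsilon^\mu\le-\tfrac12|Su|^2\varrho_\epsilon^{-3}+C\sqrt\epsilon\,u_t^2/t.$$
Derivatives of $\zeta_\epsilon$ contribute $o(1)$, since $u=v$ on their support. So $\mathcal M_\epsilon$ satisfies (5.6) with an additional error $C\sqrt\epsilon$.

Near the cone,
$$e+\tfrac rtu_tu_r=\tfrac12\big(|Lu|^2+|\nabla_\perp u|^2-2F(u)\big)+O(|1-r/t|\,e_+).$$
Use (5.1) for this term, and Hardy's inequality for the terms containing $d$. After a smooth cutoff, the region $r>\beta t$ contributes $O(\sqrt{1-\beta})$ to $\mathcal M_\epsilon(\tau)$, uniformly in $\tau$ and in $\epsilon\le1-\beta$.

Hence $\mathcal M_\epsilon$ converges uniformly, as $\epsilon\to0$, to a bounded function $\mathcal M$ that satisfies (5.6). The same bound and Lemma 5.2 give the last assertion. ∎

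**Proposition 5.4.** *Every sequence $\tau_n\to t_\infty$ is good, and $H_\chi(t)$ converges as $t\to t_\infty$.*

*Proof.* Write $\mathfrak b_j=\mathfrak b(e^j)$ and $\mathcal M_j=\mathcal M(e^j)$. By Lemma 5.2 and a contradiction argument, there are $l_0$ and $\epsilon_0>0$ with the following property. If $e^j$ is close to $t_\infty$ and $\mathfrak b_i\le\epsilon_0$ for $|i-j|\le l_0$, then hypothesis (2) of Proposition 3.3 holds for $\tau\in[e^j,e^{j+1}]$.

Suppose that $\mathfrak b_j\not\to0$. Decrease $\epsilon_0$ so that infinitely many indices satisfy $\mathfrak b_j>\epsilon_0$. Let $j<j'$ be consecutive such indices. We claim that
$$\mathcal M_{j'}\le\mathcal M_j-c_0\epsilon_0+o(1). \tag{5.7}$$
This contradicts the boundedness of $\mathcal M$.

If $j'-j$ stays bounded, (5.7) follows from (5.6). Suppose that $j'-j\to\infty$. Choose $l\to\infty$, with $l\le(j'-j)/3$, so slowly that the errors in (5.6) have sum $o(1)$ over $[j,j+l]$ and over $[j'-l,j']$. The sums of $\mathfrak b_i$ over these two intervals are bounded. So their middle thirds contain indices $k$ and $k'$ for which $e^k$ and $e^{k'}$ are good sequences.

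Apply Proposition 3.3 with any $T\in[e^{k-1},e^{k+1}]$ and $R\in[e^{k'-1},e^{k'+1}]$. Hypothesis (2) holds because $\mathfrak b_i\le\epsilon_0$ for $j<i<j'$. Hypothesis (3) follows from goodness and Lemmas 5.2 and 3.2. Also $\Theta\lesssim\eta^2\to0$, because $\eta^2$ is bounded by a tail of a fixed convergent series. Thus $H_\chi(R)\le H_\chi(T)+o(1)$.

Averaging gives $\mathcal M_{k'}\le\mathcal M_k+o(1)$. Together with (5.6) on $[j,k]$ and $[k',j']$, this proves (5.7).

So every sequence is good. Proposition 3.3 now gives $H_\chi(R)\le H_\chi(T)+o(1)$ whenever $T<R$ both tend to $t_\infty$. Since $H_\chi$ is bounded, it converges. ∎

### 5.3. The radiation

**Proposition 5.5.** *In the global case there is a free wave $u_{\rm rad}$ with $\|(u-u_{\rm rad})(t)\|_{\mathcal H(r>\beta_1t)}\to0$. In the blow-up case, $\|u(t)\|_{\mathcal H(\beta_1t<r<t)}\to0$.*

*Proof.* Fix $c$ with $1-2c>\beta_1$. By Proposition 5.4 and Lemma 5.2, the energy in $\beta_1t<r<\beta t$ tends to zero for each $\beta<1$. With (5.2), we can choose $\tau_j\in[e^{2j-1},e^{2j+1}]$ such that $\omega_c(\tau_j)\to0$. Put $\phi_j=\phi_{\tau_j}$. By (5.3), $\phi_j(t)$ has energy $o(1)$ outside $t-c\tau_j<r<t$, uniformly in $t\ge\tau_j$.

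In the global case, let $i<j$ and use (5.4) at a time $t\ge\tau_j$. On $r>t-c\tau_i$ we have $\phi_i=\phi_j+o(1)$ in energy, and elsewhere $\phi_i=o(1)$. So $\langle\vec\phi_i,\vec\phi_j\rangle_{\mathcal H}=\|\vec\phi_i\|_{\mathcal H}^2+o(1)$, which gives
$$\|\vec\phi_j-\vec\phi_i\|_{\mathcal H}^2=\|\vec\phi_j\|_{\mathcal H}^2-\|\vec\phi_i\|_{\mathcal H}^2+o(1).$$
The bounded sequence $\|\vec\phi_j\|^2_{\mathcal H}$ is thus asymptotically nondecreasing, so it converges. Hence $\phi_j$ converges to a free wave $\phi_\infty$. Let $u_{\rm rad}$ be the sum of $\phi_\infty$ and the free wave to which $v$ scatters. Then (5.4), for $\tau_j\le t\le\tau_{j+1}$, gives the conclusion near the cone. In $r<\beta t$ the energy of a free wave tends to zero.

In the blow-up case, fix $\delta$ and use (5.4) at the fixed time $t_0/2$. The norm of $d(t_0/2)$ on a shell of width $c\tau_j$ tends to zero. So $\limsup\|\vec\phi_j\|_{\mathcal H}\lesssim\delta$. Since $\delta$ is arbitrary, $\phi_j\to0$, and (5.4) gives the conclusion. ∎

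## 6. Proofs of the main results

**Proof of Theorem 1.** Work in the coordinates of Section 5, and let $t_n\to t_\infty$. The sequence is good by Proposition 5.4. Lemma 5.2 gives, after extraction, finitely many rays $x=\ell_it$.

Choose $R_n$ with $R_n/t_n\to0$ slowly. Then each $(u(t_n+\cdot,\ell_it_n+\cdot),R_n)$ is a cluster of velocity $\ell_i$. Moreover, $u(t_n)\to0$ in $\mathcal H$ on the part of $\{r\le\beta_1t_n\}$ outside the balls $B(\ell_it_n,R_n)$.

Apply Proposition 4.2 in each ball, and Proposition 5.5 in $r>\beta_1t_n$. The radiation has norm $o(1)$ on $r\le\beta_1t_n$. Each travelling wave has norm $o(1)$ outside its own ball. In the blow-up case, do this at each singular point; outside the corresponding cones, $\vec u(t)\to\vec u_{\rm rad}$. This gives the decomposition and the properties of the parameters.

Finally, $\gamma\int e_\ell(Q_\ell)\,dx=E(Q)$, so $H_\chi(t_n)\to\sum_jE(Q^j)$. By Proposition 5.4, this sum does not depend on the sequence. In the blow-up case we add these limits over the singular points. ∎

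**Proof of Theorem 2.** For any $R_n\to\infty$, the constant sequence $(u,R_n)$ is a cluster. It satisfies (4.1) after a fixed rescaling. Proposition 4.1 gives $Z_\ell u=0$. ∎

**Proof of Corollary 3.** The solution is bounded, so Theorem 1 applies at both ends of its interval. Compactness modulo translations and dilations allows only one profile and no dispersing part. So at each end the radiation vanishes and $J=1$. The velocity $\ell$ is determined by the conserved energy and momentum. If $u$ is global, Theorem 2 applies.

Otherwise, after a point reflection and a translation, the interval is $(0,T_+)$ and $u$ is supported in $|x|\le t$. Place the vertex at $-a(1,\ell)$, with $a$ large, and fix $\chi$ equal to $1$ near $\ell$. Then $H_\chi(t)\to\gamma\int e_\ell$ as $t\to0$. The same limit holds as $t\to T_+$. When $T_+<\infty$, this uses that the centre of energy moves with velocity $\ell$, so the second singular point is $\ell T_+$.

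If $T_+<\infty$, then $\chi=1$ on the support of $u$, and (2.4) gives $(S+aZ_\ell)u=0$. If $T_+=\infty$, extend $u$ by zero to $t<0$. Proposition 3.3 applies with $v=0$ for large $a$, and gives the same identity on $\operatorname{supp}\chi$. Comparing two large values of $a$ yields $Z_\ell u=0$. This is impossible for a nonzero solution supported in $|x|\le t$. ∎
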